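\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\PSL}{{\mathrm{PSL}}}
\newcommand{\Mat}{{\mathrm{Mat}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}

\begin{document}

\title{On the conjugacy growth functions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unbounded non-decreasing function of at most
exponential growth is equivalent to the conjugacy growth function of a
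finitely generated amenable group. The group can be chosen simple,
periodic and of exponential growth. In particular, the conjugacy growth
of an amenable group can tend to infinity arbitrarily slowly. This
disproves both parts of a conjecture of Guba and Sapir, and describes
all unbounded conjugacy growth functions of amenable groups.
\end{abstract}

\maketitle

\section{Introduction}

Free homotopy classes of loops in a manifold correspond to conjugacy
classes of its fundamental group. Counting closed geodesics, as in the
work of Margulis \cite{Mar}, therefore leads to the following invariant.

\begin{df}
Let $G$ be a group with a fixed finite generating set. Its {\em conjugacy
growth function} $g_c(n)$ is the number of conjugacy classes that contain
an element of length at most $n$. Two non-decreasing functions $f,g$ are
{\em equivalent} if $f(n)\le Cg(Cn)$ and $g(n)\le Cf(Cn)$ for some $C$
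and all large $n$.
\end{df}

For general groups this function is subject to no restrictions beyond the
obvious ones. Ivanov \cite[Theorem 41.2]{Ol} and Osin \cite{Osin} found
infinite groups for which it is bounded. Hull and Osin \cite{HO} realized
every non-decreasing function of at most exponential growth. All these
groups come from small cancellation theory. In contrast, a solvable group
\cite{BC} or a linear group \cite{BCLM} is either virtually nilpotent or
has exponential conjugacy growth. Fink \cite{Fink} obtained
superpolynomial lower bounds for a class of branch groups. Guba and Sapir
expected amenable groups to behave like solvable ones.

\begin{con}[{\cite[Conjecture 2.1]{GS}}]\label{c1}
Let $G$ be a finitely generated amenable group.
\begin{enumerate}
\item If the growth of $G$ is exponential, then so is its conjugacy growth.
\item If the conjugacy growth of $G$ is polynomial, then $G$ is virtually
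nilpotent.
\end{enumerate}
\end{con}

Part (2) would strengthen Gromov's theorem \cite{Gromov}. We show that,
on the contrary, amenability puts no restriction on an unbounded
conjugacy growth function.

\begin{theorem}\label{main}
Let $f\colon\N\to\N$ be non-decreasing, unbounded, and bounded above by an
exponential function. Then there is a $2$-generated simple periodic
amenable group of exponential growth whose conjugacy growth function is
equivalent to $f$.
\end{theorem}

\begin{cor}\label{cor}
Up to equivalence, finitely generated amenable groups have the same
unbounded conjugacy growth functions as arbitrary finitely generated
groups. For every unbounded non-decreasing $f$ there is an amenable group
of exponential growth with $g_c(n)\le f(n)$ for all large $n$.
\end{cor}

For the second statement, apply the theorem to
$\min(n,\lfloor\sqrt{f(n)}\rfloor)$. So both parts of Conjecture \ref{c1}
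fail, and no weaker unbounded lower bound holds, even along a sequence of
radii. Bounded functions are not covered by Theorem \ref{main}; we discuss
them in Section \ref{last}. The equivalence used in \cite{HO} is finer than
ours, since it allows no constant outside the argument. The two agree for
functions such that $f(Cn)\ge 2f(n)$ for some $C$ and all large $n$.

The first infinite finitely generated simple amenable groups were found by
Juschenko and Monod \cite{JM}, and the first periodic ones by Nekrashevych
\cite{Nek}, using topological dynamics. Our groups are limits of wreath
products in Grigorchuk's space of marked groups \cite{Grig}. The proof has
two main ingredients. The first is that a wreath product $W=L\wr P$ is a
limit of groups of the form $L'\wr W$ (Lemma \ref{double}), so a new layer
of lamps is always available. The second is that one such layer can be
deformed into a finite group $\SL_d(\F_q)$, in which prescribed short
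elements become conjugate. A sieve argument and the Lang--Weil estimate
allow us to do this while creating very few orders of elements (Lemma
\ref{special}). This is what controls $g_c(n)$ at all radii.

Several of the tools are old. Truncated wreath products go back to Baumslag
\cite{Baum}; see also \cite{KM,GT}. Isolating one lamp by a commutator is a
device of B.~H. and H.~Neumann \cite{NN}. Making elements conjugate by means
of permutation representations is the idea behind Hall's universal group
\cite{Hall}. The deformations in Lemmas \ref{double} and \ref{deform} are a
form of bending \cite{JMil}. The use of transience in Lemma \ref{growth} is
in the spirit of \cite{KV}.

\section{Wreath products}

A {\em marked group} is a group with a surjection from the free group on
$x_1,x_2$. Elements of this free group are called {\em words}. Let $B(n)$
be the set of words of length at most $n$, so $|B(n)|\le5^n$, and let
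$B_H(n)$ be its image in a marked group $H$. The {\em growth rate} of $H$ is
$\omega(H)=\lim|B_H(n)|^{1/n}=\inf|B_H(n)|^{1/n}$.

Two marked groups are {\em $r$-close} if the same words of $B(r)$ are
trivial in them. This defines convergence of marked groups. Groups that
are $2n$-close have balls of radius $n$ of the same size. A homomorphism is
{\em marked} if it respects the markings. If $H\to H'\to H''$ are marked
homomorphisms and $H$ is $r$-close to $H''$, then $H'$ is $r$-close to both.

Wreath products are restricted: $L\wr H=L^{(H)}\rtimes H$, and
$L\wr_\Omega H=L^{(\Omega)}\rtimes H$ for a left $H$-set $\Omega$. When
$L\wr H$ is marked, $H$ carries the quotient marking. We use the simple
groups $\Lambda_\ell=\PSL_2(\F_\ell)$, $\ell=5,7,11$, of orders
$60,168,660$, and we write $A=\Lambda_5$. For each of these groups there
are two primes dividing its order such that no proper subgroup has order
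divisible by both. The pairs are $\{3,5\}$, $\{2,7\}$ and $\{2,11\}$.

\begin{lemma}\label{cycles}
Let $L$ be finite, and let $g\in L\wr_\Omega H$ have an image $\bar g\in H$
of finite order $e$. Then $g$ has order $be$, where $b$ divides $|L|$. If
$b=1$ and the point stabilizers of $\la\bar g\ra$ in $\Omega$ have orders
prime to $|L|$, then $g$ is conjugate to $\bar g$.
\end{lemma}

\proof The element $g^e$ lies in the base group, which gives the first
claim. If $g^e=1$, then the product of the coordinates of $g$ along a cycle
of $\bar g$ of length $k$ has order dividing $e/k$, the order of the
stabilizer. So all these products are trivial. The coordinates can then be
removed one after another by conjugating in the base group.
\endproof

\subsection{Truncated wreath products}

For a symmetric subset $D\subseteq H\setminus\{1\}$ put
$$\Sigma_L(H,D)=\la H,L\mid [L,gLg\iv]=1,\ g\in D\ra .$$
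Write $L_x=xLx\iv$ and $a_x=xax\iv$ for $x\in H$, $a\in L$. The group
$\Sigma_L(H,D)$ is the semidirect product of $H$ with the graph product of
the groups $L_x$, in which $L_x$ and $L_y$ commute when $x\iv y\in D$. It maps
onto $L\wr H=\Sigma_L(H,H\setminus\{1\})$. A set $S\subseteq H$ is a
{\em clique} if $x\iv y\in D$ for all distinct $x,y\in S$. The groups $L_x$,
$x\in S$, then generate their direct sum, denoted by $L^S$.

Suppose that $L$ is finite and $L\wr H$ is marked. Write the image of $x_i$
as an expression $X_i$ consisting of a product of conjugates of elements of
$L$ by words in the generators of $H$, followed by the $i$-th generator of
$H$. These expressions make sense in $\Sigma_L(H',D)$ for any marked group
$H'$.

\begin{lemma}\label{trunc}
There is a constant $c$ such that for every $r$ there is $r'\ge r$ with the
following property. If $H'$ is $r'$-close to $H$ and
$D\supseteq B_{H'}(r')\setminus\{1\}$, then $X_1,X_2$ define a marking of
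$\Sigma_L(H',D)$, the projection onto $H'$ is marked, and:
\begin{itemize}
\item[(a)] $\Sigma_L(H',D)$ and its quotient $L\wr H'$ are $r$-close to
$L\wr H$;
\item[(b)] all elements of $L$ have length at most $c$, and each
$x_i^{\pm1}$ is a product of at most $c$ elements of $\bigcup L_x$ and an
element of $H'$;
\item[(c)] the image of $B(r)$ lies in $L^SH'$ for some clique $S$.
\end{itemize}
\end{lemma}

\proof Call the elements of $L$ and the generators of $H$ standard letters.
In $L\wr H$, express each standard letter through $X_1,X_2$. Let $c$ bound
the lengths of these expressions and of $X_1,X_2$. Take $r'$ even. Then
$S=B_{H'}(r'/2)$ is a clique. A product of at most $r'/2$ standard letters
can be rewritten in $\Sigma_L(H',D)$ as an element of $L^S$ followed by an
element of $S$. Whether it is trivial depends only on which words of
$B(r')$ are trivial in $H'$. So the answer is the same in
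$\Sigma_L(H',D)$, in $L\wr H'$ and in $L\wr H$. For large $r'$ this applies
to the identities expressing the standard letters through $X_1,X_2$, and to
all products of at most $r$ factors $X_i^{\pm1}$. All the claims follow.
\endproof

\begin{lemma}\label{double}
Let $L,L'\in\{\Lambda_5,\Lambda_7,\Lambda_{11}\}$, and let $W=L\wr P$ be a
marked group with $P$ infinite. For every $r$ there is a marking of
$L'\wr W$ which projects to the given marking of $W$ and makes $L'\wr W$
$r$-close to $W$.
\end{lemma}

\proof By Lemma \ref{trunc}, there is a finite $D$ such that
$\Sigma=\Sigma_L(P,D)$ is $r$-close to $W$. It is enough to lift the natural
map $\Sigma\to W$ to a surjection $\psi\colon\Sigma\to L'\wr W$.

Let $C=L^D$, a finite subgroup of $W$. Fix $a\in L\setminus\{1\}$ and
$h\in P\setminus(D\cup\{1\})$. The element
$$(1-a_1)(1-a_h)(1-h)\sum_{x\in C}x$$
of the group ring $\Z W$ involves eight distinct left cosets of $C$, because
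$1,h,h\iv\notin D$. So its non-zero coefficients are $\pm1$. Its support $T$
contains $1$ and projects onto $\{1,h\}\subset P$.

Choose $w\in W$ such that $T\cap w\iv Tw=\{1\}$ and the image
$\bar w\in P$ is not in $D\cup\{1,h,h\iv\}$. This is possible. Indeed, the
excluded elements lie in finitely many cosets of the base group and of
centralizers of non-trivial elements. All these subgroups have infinite
index in $W$, and finitely many cosets of such subgroups cannot cover a
group \cite{Neu}.

Take $z_1,z_2\in L'$ whose orders are the two primes attached to $L'$. Let
$z\in L'^{(W)}$ be equal to $z_1$ on $C$, to $z_2$ on $Cw$, and to $1$
elsewhere. Then $z$ commutes with $C$. For $g\in D$ the supports of $z$ and
$gzg\iv$ are disjoint, since they project to $\{1,\bar w\}$ and
$\{g,g\bar w\}$. Also $L_g,L_{g\iv}\le C$. Hence the subgroup $\la L,z\ra$
of $L'\wr W$ commutes with its conjugate by any $g\in D$. So we get a
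homomorphism $\psi$ lifting $\Sigma\to W$ if we put
$$\psi(x)=x\quad(x\in P),\qquad \psi(b)=zbz\iv\quad(b\in L).$$

Let $M$ be the intersection of $\psi(\Sigma)$ with the base group
$L'^{(W)}$. Consider the finitely supported functions with values in
$\la z_1\ra$ over $\{1,h\}$, with values in $\la z_2\ra$ over the disjoint
set $\{\bar w,h\bar w\}$, and trivial elsewhere. They form an Abelian group
which contains $z$ and $hzh\iv$ and is normalized by $a_1$ and $a_h$. In
additive notation, the base components of $\psi(a_1)$ and $\psi(a_h)$ are
$(1-a_1)z$ and $(1-a_h)hz$. Since $a_1$ and $a_h$ commute in $W$, we obtain
$$\psi(a_1a_ha_1\iv a_h\iv)=(1-a_1)(1-a_h)(1-h)z\in M .$$
This function has values $z_1^{\pm1}$ on $T$ and $z_2^{\pm1}$ on $Tw$, and
is trivial elsewhere. Suitable powers of it have supports $T$ and $Tw$.
Conjugate the second power by an element of $\psi(\Sigma)$ lying over
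$w\iv$. We get $\varphi_1,\varphi_2\in M$ with supports $T$ and $w\iv Tw$,
whose values at $1$ have the same orders as $z_1$ and $z_2$.

By the choice of the two primes, evaluation at $1$ maps $M$ onto $L'$. After
conjugating $\varphi_1$ in $M$ we may therefore assume that $\varphi_1(1)$
and $\varphi_2(1)$ do not commute. Then $[\varphi_1,\varphi_2]$ has support
$\{1\}$, and its conjugates in $M$ generate the copy of $L'$ at $1$. Since
$\psi(\Sigma)$ maps onto $W$, it is the whole group $L'\wr W$.
\endproof

\subsection{Growth}

The next lemma is needed only for the lower bounds in Theorem \ref{main}.
The point is that its constants do not depend on $H$.

\begin{lemma}\label{growth}
Let $1<\lambda_1<\lambda_2$ and $c\ge1$. There is $k\ge5$ such that the
following holds for all large $n$. Let $H$ be a marked virtually Abelian
group of rank at least $k$ with $|B_H(n)|\ge\lambda_2^n$. Then:
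\begin{itemize}
\item[(a)] for every $s\ge1$ there are at least $\lambda_1^{sn}$ subsets of
$H$ of the form $\{p_0,\ldots,p_s\}$ with $p_0=1$ and
$p_{i-1}\iv p_i\in B_H(n)$;
\item[(b)] if $L\ne1$ is finite and $L\wr H$ has a marking over that of $H$
satisfying Lemma \ref{trunc}(b) with the constant $c$, then
$\omega(L\wr H)\ge\lambda_1$.
\end{itemize}
\end{lemma}

\proof Choose $k$ with $\lambda_2^{1-4/k}>\lambda_1$. The constants $C_i$
below depend only on $k$. By \cite[Section 1]{LMTT}, there is
$\varepsilon_k>0$ such that $|B_H(m)|\ge\varepsilon_km^k$ for all $m$ and all
groups $H$ of growth degree at least $k$. By \cite{CSC}, this gives a
$k$-dimensional isoperimetric inequality with a uniform constant. That in
turn gives the Sobolev inequality (see \cite[Sections 4, 5]{Woess})
$$\|\varphi\|_{2k/(k-2)}^2\le C_1\sum_{i=1,2}\|\varphi-T_{x_i}\varphi\|_2^2,
\qquad\varphi\in\ell^2(H),$$
where $T$ is the right regular representation.

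Put $B=B_H(n)$ and $\Delta=|B|$. Let $\mu$ be the uniform probability
measure on $B$, let $T_\mu$ be the average of the operators $T_b$ over
$b\in B$, and let $\mathcal E(\varphi)=\la(1-T_\mu)\varphi,\varphi\ra$. We
have
$$\|\varphi-T_{x_i}\varphi\|_2\le\|\varphi-T_b\varphi\|_2+
\|\varphi-T_{bx_i}\varphi\|_2.$$
Square this and average over $b\in B_H(n-1)$, a set of size at least
$\Delta/5$. We get $\|\varphi\|^2_{2k/(k-2)}\le C_2\mathcal E(\varphi)$. For
$0<\theta<1$ and $\varphi=\sum_{t\ge0}\theta^tT_\mu^t\mu$ it follows that
$$\theta\mathcal E(\varphi)\le\la(1-\theta T_\mu)\varphi,\varphi\ra
=\la\mu,\varphi\ra\le\|\mu\|_{2k/(k+2)}\,(C_2\mathcal E(\varphi))^{1/2}.$$
Hence $\theta\la\mu,\varphi\ra\le C_2\|\mu\|^2_{2k/(k+2)}=C_2\Delta^{2/k-1}$.
Let $\theta\to1$. For the random walk $p_0=1,p_1,\ldots$ with steps
distributed according to $\mu$ we obtain
$$1\le\gamma:=\sum_{t\ge1}\mathrm{Prob}(p_t\in B)\le C_2\Delta^{2/k}.$$

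The expected number of pairs $0\le i<j\le s$ with $p_i\iv p_j\in B$ is at
most $s\gamma$. So at least $\Delta^s/2$ paths of length $s$ have at most
$2s\gamma$ such pairs. Let us count those of them that visit a given set
$S$ and no other points. There are at most $2^s$ choices for the numbers of
visits to the points of $S$. For each choice, form a graph with one vertex
for each visit, joining visits to $x$ and $y$ if $x\iv y\in B$. It has $s+1$
vertices and at most $2s\gamma$ edges. Our paths are Hamiltonian paths from
a fixed vertex of this graph. Their number is at most the product of the
degrees, which is at most $(4\gamma)^{s+1}$. So the number of sets $S$ is at
least
$$\frac{\Delta^s}{(8\gamma)^{s+1}}\ge
\left(\lambda_2^{n(1-4/k)}/C_3\right)^s.$$
This proves (a).

For each such $S$ choose words $v_1,\ldots,v_s\in B(n)$ representing the
steps of a path, and consider the elements
\begin{equation}\label{path}
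b_0v_1b_1\cdots v_sb_s\in L\wr H,\qquad b_i\in L.
\end{equation}
They have length at most $sn+(s+1)c$, and their base components have
supports of size at most $(s+1)(cn+1)$. Changing $b_i$ changes the
coordinate at $p_i$ and no other coordinate. So the $b_i$ can be chosen so
that the support contains $S$. A given support has at most $(3(cn+1))^{s+1}$
subsets of size at most $s+1$. Letting $s\to\infty$ we get
$$\omega(L\wr H)^{n+c}\ge\frac{\lambda_2^{n(1-4/k)}}{3C_3(cn+1)},$$
which gives (b) for large $n$.
\endproof

\section{Linear groups}

Let $U=\Z^4$ be the sum-zero sublattice in the permutation module of $A$ on
five points. For $p>5$ its reduction modulo $p$ is absolutely irreducible.
So the matrices $a-1$, $a\in A$, span a non-zero ideal of $\Mat_4(\F_p)$,
that is, the whole algebra. If a finite group $Q$ acts faithfully on a finite
set $\Omega$, then $A\wr_\Omega Q$ acts faithfully on
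$V=\bigoplus_{v\in\Omega}U_v$, where the $U_v$ are copies of $U$. We regard it
as a subgroup of $\SL_d(\Z)$, $d=4|\Omega|$.

\subsection{A deformation}

\begin{lemma}\label{deform}
Let $Q$ be a finite non-Abelian marked group, and let
$D\subseteq Q\setminus\{1\}$ be symmetric. Suppose that all non-trivial
conjugacy classes of $Q$ have at least $K=10^4(|D|+7)$ elements. Let $\Omega$
be a finite $Q$-set which has a free orbit and whose stabilizers have order
at most $11$. Then there is a homomorphism
$\rho_t\colon\Sigma_A(Q,D)\to\SL_d(\Z[t])$ such that:
\begin{itemize}
\item[(a)] $\rho_0$ takes values in $A\wr_\Omega Q$, commutes with the
projections onto $Q$, and is injective on $A^SQ$ for every clique $S$;
\item[(b)] if $p>5$, $\tau\ne0$ and $\F_q=\F_p(\tau)$, then the image of
$\rho_\tau$ is $\SL_d(\F_q)$.
\end{itemize}
\end{lemma}

\proof Let $\Omega_0=Q,\Omega_1,\ldots,\Omega_m$ be the orbits. The elements
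$x_1$, $x_2$ and $x_3=x_1x_2$ are non-trivial in $Q$, since $Q$ is not
cyclic. In the conjugacy class of an element of order greater than $2$,
choose $g_1,g_2,g_3$ so that the $g_i^{\pm1}$ are six distinct elements
outside $D$. We choose ordered pairs $(y,y')$ of points of $\Omega$:
\begin{itemize}
\item for $0\le i<m$, one pair in $\Omega_i\times\Omega_{i+1}$ and one pair in
$\Omega_{i+1}\times\Omega_i$;
\item for $i=1,2,3$, a pair $(y_i,y_i')$ in $\Omega_0\times\Omega_0$ with
$y_i'=y_ix_i$.
\end{itemize}
Let $Y'$ consist of the second members of the pairs. Let $Y$ consist of the
first members and the three points $y_i''=g_i\iv y_i'$. We require:

\smallskip
$(*)$ {\em All these points are distinct. No element of
$D\cup\{g_1^{\pm1},g_2^{\pm1},g_3^{\pm1}\}$ takes a point of $Y\cup Y'$ into
$Y\cup Y'$, except that $g_iy_i''=y_i'$ and $g_i\iv y_i'=y_i''$.}
\smallskip

To achieve this, choose the points at random, separately in each orbit. An
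orbit contains at most $11$ of them, so it gives at most $121(|D|+7)$
forbidden equations $gv=v'$. If $v,v'$ are chosen independently, the equation
has probability at most $11/|Q|$. If they are the same point, it says that a
random conjugate of $g$ lies in a given stabilizer, and has probability at
most $10/K$. An equation between $y_i$ and $y_i'$ or $y_i''$ prescribes the
value of $y_ix_iy_i\iv$, and has probability at most $1/K$. A forbidden
equation between $y_i'$ and $y_i''$ never holds. Since
$11\cdot121(|D|+7)<K$, a good choice exists.

For $a\in A$, let $\hat a$ act as $a$ on $U_y$ for $y\in Y$, and trivially on
the other summands of $V$. Let $X$ map $U_{y'}$ identically onto $U_y$ for
each pair $(y,y')$, and kill the other summands. Then $X^2=0$ and
$X\hat a=X$. Let $Q$ act by permuting the summands, and put
$$\rho_t(a)=(1+tX)\hat a(1-tX)=\hat a+t(1-\hat a)X .$$
The operator $\rho_t(a)-1$ has image in the span of the $U_y$, $y\in Y$, and
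kills $U_v$ for $v\notin Y\cup Y'$. By $(*)$, for $g\in D$ and $b\in A$ its
products with $g\rho_t(b)g\iv-1$ vanish in both orders. So $\rho_t$ is a
homomorphism. If $S$ is a clique, then the sets $xY$, $x\in S$, are disjoint.
This gives (a).

Let $\Gamma$ be the image of $\rho_\tau$. For $v\ne w$ in $\Omega$, denote by
$E_{vw}(M)$ the identity matrix plus the block $M$ in position $(v,w)$. Take
$\alpha=\rho_\tau(a)$ and $\beta=g_i\rho_\tau(b)g_i\iv$. By $(*)$ we have
$(\beta-1)(\alpha-1)=0$. Moreover, $(\alpha-1)(\beta-1)$ has a single non-zero
block, equal to $\tau(1-a)(b-1)$, in position $(y_i,y_i')$. Here we use that
$g_iY$ meets $Y\cup Y'$ only in $y_i'$, and that $y_i''$ belongs to no pair.
Hence
$$\alpha\iv\beta\iv\alpha\beta=1+\alpha\iv\beta\iv(\alpha\beta-\beta\alpha)
=E_{y_iy_i'}\bigl(\tau(a\iv-1)(b-1)\bigr).$$
For distinct $v,w\in\Omega_0$, let $I_{vw}$ be the additive group of all
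$\xi\in\F_q$ such that $E_{vw}(\xi M)\in\Gamma$ for all $M\in\Mat_4(\F_p)$.
Multiplying the above commutators and conjugating by $Q$, we see that
$\tau\in I_{v,vx_i}$ for all $v\in\Omega_0$ and $i=1,2,3$.

Taking commutators gives $I_{uv}I_{vw}\subseteq I_{uw}$ for distinct $u,v,w$.
Since $x_1,x_2$ generate $Q$ as a semigroup, all $I_{vw}$ are non-zero. The
same inclusions then show that they all have the same size. For $w=vx_1x_2$
the group $I_{vw}$ contains both $\tau$ and $\tau^2$, so
$I_{uv}\tau=I_{uw}=I_{uv}\tau^2$. Thus $I_{uv}$ is a non-zero vector space
over $\F_p(\tau)$, and so all these groups are equal to $\F_q$.

Call $(v,w)$ {\em full} if $E_{vw}(M)\in\Gamma$ for all $M\in\Mat_4(\F_q)$.
This relation is $Q$-invariant, and transitive on distinct points. Suppose
that all pairs of distinct points of $\Omega_0\cup\dots\cup\Omega_i$ are full;
we have proved this for $i=0$. Fix $v\in\Omega_0\setminus(Y\cup Y')$. For the
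chosen pair $(y,y')\in\Omega_{i+1}\times\Omega_i$ we have
$$\alpha E_{y'v}(M)\alpha\iv=E_{y'v}(M)E_{yv}(\tau(1-a)M),$$
so $(y,v)$ is full. For the chosen pair $(y,y')\in\Omega_i\times\Omega_{i+1}$
we have
$$\alpha\iv E_{vy}(M)\alpha=E_{vy}(Ma)E_{vy'}(\tau M(1-a)),$$
so $(v,y')$ is full. By invariance and transitivity the assumption holds for
$i+1$. So all pairs are full, and $\Gamma=\SL_d(\F_q)$.
\endproof

\subsection{Specializations with few orders}

We need the following standard result of sieve theory: {\em for every monic
$h\in\Z[x]$ there is $\nu$ such that $h(p)$ has at most $\nu$ prime factors,
counted with multiplicity, for infinitely many primes $p$.} To obtain it,
remove the factors $x$ from $h$, and restrict $p$ to a reduced residue class
on which the contribution to $h(p)$ of the primes up to $\deg h+1$ is
constant. The fundamental lemma of the sieve and the Bombieri--Vinogradov
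theorem (see \cite{FI}) then give $\delta>0$ and infinitely many $p$ for which
all other prime factors of $h(p)$ exceed $p^\delta$.

Fix $d\ge2$, and write $q=p^{d!}$. Then $|\SL_d(\F_q)|$ is a monic polynomial
in $p$ divisible by $q-1$. So there are a number $\nu(d)$ and an infinite set
of primes $\mathcal P_d$ on which $|\SL_d(\F_q)|$ has at most $\nu(d)$ prime
factors. Passing to a subset, we may assume that $q-1$ has a fixed number of
prime factors, and that the $i$-th smallest one is constant or tends to
infinity, for each $i$. Thus
$$q-1=M\pi\qquad(p\in\mathcal P_d),$$
where $M$ is constant and the least prime factor of $\pi=\pi(p)$ tends to
infinity.

\begin{lemma}\label{special}
Let $\mathcal G$ be a finite set of matrices $g\in\SL_d(\Z[t])$ such that
$g(0)$ has finite order. For all large $p\in\mathcal P_d$ there is $\tau\ne0$
with $\F_p(\tau)=\F_q$ and the following property. For each $g\in\mathcal G$
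we have $g(\tau)=g'g''$, where $g'$ and $g''$ are powers of $g(\tau)$ of
coprime orders, $g'$ has the same order as $g(0)$ and the same eigenvalues as
$g(0)$ modulo $p$, and $g''$ has order $1$, $p$, $\pi$ or $p\pi$.
\end{lemma}

\proof Let $E$ be the splitting field over $\Q(t)$ of the characteristic
polynomials of all $g\in\mathcal G$. Its Galois group embeds in a product of
symmetric groups of degree $d$, so its exponent divides $d!$. Choose a place of
$E$ over $t=0$, with residue field $k$ and completion $k((u))$. The extension
$k/\Q$ is Galois, and its group is a quotient of the decomposition group. So
this group also has exponent dividing $d!$. Hence every residue field of the
ring of integers $\mathcal O_k$ over a prime $p$ embeds in $\F_q$.

Each eigenvalue $\theta$ of $g\in\mathcal G$ is integral over $\Z[t]$, so it
lies in $k[[u]]$. The constant terms $\zeta_\theta$ are the eigenvalues of
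$g(0)$, so they are roots of unity. Therefore
$$\theta=\zeta_\theta\eta_\theta^M\quad\text{with}\quad
\eta_\theta\in1+uk[[u]].$$
Let $\mathcal A\subset k[[u]]$ be the ring generated by $\mathcal O_k$, $t$
and all $\eta_\theta$. It is a finitely generated $\Z[t]$-module. Since
$k((u))$ is a regular extension of $k$, the generic fiber of
$\mathrm{Spec}\,\mathcal A$ over $\mathcal O_k$ is a geometrically integral
curve. So are all but finitely many of the other fibers \cite[9.7.7]{EGA}.
They are all given by the same equations, so by the Lang--Weil estimate
\cite{LW} each has $q+O(\sqrt q)$ points over $\F_q$. The number of
homomorphisms $\mathcal A\to\F_q$ with a given image $\tau$ of $t$ is bounded
independently of $p$. So there is $\delta>0$ such that, for large $p$, at least
$\delta q$ values of $\tau$ occur.

Under such a homomorphism $\eta_\theta$ has a non-zero image, because
$\det g=1$. So the image $\xi_\theta$ of $\eta_\theta^M$ lies in the subgroup
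of order $\pi$ of $\F_q^*$. If $\eta_\theta^M$ is algebraic over $\Q$, then it
is a constant series, and $\xi_\theta=1$. Otherwise its minimal polynomial
$\Phi(t,x)\in\Z[t,x]$ over $\Q(t)$ is irreducible and involves $t$. The
coefficients of $\Phi$, as a polynomial in $t$, are then coprime in $\Q[x]$.
So they have no common root in characteristic $p$ when $p$ is large. It follows
that a given value of $\xi_\theta$ occurs for at most $\deg_t\Phi$ values of
$\tau$.

The number $\pi$ has boundedly many prime factors, and they tend to infinity.
So only $o(q)$ elements of the cyclic group of order $\pi$ fail to generate it.
Also, only $o(q)$ elements of $\F_q$ lie in proper subfields. Hence for large
$p$ we can choose the homomorphism so that $\F_p(\tau)=\F_q$ and each
$\xi_\theta$ has order $1$ or $\pi$.

The eigenvalues of $g(\tau)$ are the products of the images of $\zeta_\theta$
with $\xi_\theta$. Its unipotent part has order $1$ or $p$, since $p>d$. For
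large $p$ the order of $g(0)$ is prime to $p\pi$. It remains to take for $g''$
the part of $g(\tau)$ of order dividing $p\pi$, and for $g'$ the complementary
part.
\endproof

\section{Amenable groups}

In this section we prove Theorem \ref{main}. In the group that we construct,
conjugacy classes will be distinguished by the following invariant.

\begin{df}
A {\em coloring} of a finite group assigns a non-negative integer to each
conjugacy class of subgroups of order $7$ or $11$. For $\ell=7,11$ let
$\chi_\ell(g)$ be the color of the subgroup of order $\ell$ in $\la g\ra$, or
$0$ if there is no such subgroup. The {\em type} of $g$ consists of its order
and the numbers $\chi_7(g)$, $\chi_{11}(g)$.
\end{df}

A coloring can be pulled back along a homomorphism, with subgroups of the
kernel getting color $0$. Suppose that $g$ maps to $\bar g$, and the order of
$g$ is $b$ times the order of $\bar g$. Then
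\begin{equation}\label{pull}
\chi_\ell(g)=\chi_\ell(\bar g)\ \text{ if }\ell\nmid b,\qquad
\chi_\ell(g)=0\ \text{ if }\ell\mid b.
\end{equation}

Non-zero colors will be created on the following subgroups. Let
$\ell\in\{7,11\}$, and fix $a\in\Lambda_\ell$ of order $\ell$. A {\em pattern}
in a group $H$ is a finite set $S\ni1$ with $|S|\ge3$. Let
$u_S\in\Lambda_\ell\wr H$ be the element of the base group equal to $a\iv$ at
$1$, to $a$ on $S\setminus\{1\}$, and trivial elsewhere. No element of order
$\ell$ in $\Lambda_\ell$ is conjugate to its inverse, because
$\ell\equiv3\pmod4$. So in every generator of $\la u_S\ra$ the coordinate at
$1$ is the only non-trivial coordinate that is conjugate to no other. Hence
\begin{equation}\label{pattern}
g\la u_S\ra g\iv=\la u_{S'}\ra\ \text{ implies that $S=S'$ and $g$ is in the
base group.}
\end{equation}

\subsection{The construction}

Let $\ell_j=7$ for even $j$, and $\ell_j=11$ for odd $j$. Mark
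$W_0=\Lambda_7\wr\Z$ by sending $x_1$ to the generator of $\Z$, and $x_2$ to a
function supported on $\{0,1\}$ with values of orders $2$ and $7$. This group
has exponential growth. Fix $\lambda$ with $1<\lambda<\omega(W_0)$. Fix an
integer $\kappa_0$ such that $\lambda^{\kappa_0m}\ge f(m)+2\cdot5^m$ for all
$m\ge1$, and put $\kappa=4(\kappa_0+1)$.

We construct marked groups $W_j=\Lambda_{\ell_j}\wr P_j$, non-trivial free
Abelian normal subgroups $Z_j$ of finite index in $P_j$, colorings of the
groups $P_j/Z_j$, and strictly increasing sequences of integers $n_j,R_j$. They
will satisfy the following conditions, the last two only for $j\ge1$.
\begin{itemize}
\item[(A)] $\omega(W_j)>\lambda$.
\item[(B)] All words of $B(R_j)$ have finite order in $W_j$.
\item[(C)] For every prime $N$, the group $\Lambda_{\ell_j}\wr(P_j/NZ_j)$ with
the pulled back coloring has at most $f(R_j)$ types of elements.
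\item[(D)] For every $m\ge n_j$ there are at least $f(m)+5^m$ patterns
$S\subset P_j$ such that $u_S$ has a conjugate of length at most $\kappa m$ in
$W_j$.
\end{itemize}
We start with $P_0=Z_0=\Z$ and $n_0=R_0=0$. The passage from $j$ to $j+1$ takes
four steps. Write $\Lambda'=\Lambda_{\ell_{j+1}}$.

\medskip
{\bf Step 1. Three new layers.} The group $W_j$ is amenable, being an extension
of a locally finite group by a virtually Abelian one. Choose $r_j>2j$, larger
than all the previous $r_i$, such that in every marked group $r_j$-close to
$W_j$:
\begin{itemize}
\item there is a non-empty finite set $F$ with $|Fx_i\setminus F|\le|F|/(j+1)$
for $i=1,2$;
\item the words of $B(R_j)$ have the same orders as in $W_j$;
\item if $j\ge1$, the finitely many relations of $W_j$ recorded at the end of
the previous Step 4 hold.
\end{itemize}
Using Lemma \ref{double} three times, mark the groups
$$W^{(1)}=A\wr W_j,\qquad W^{(2)}=A\wr W^{(1)},\qquad
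W^{(3)}=\Lambda'\wr W^{(2)}$$
so that they are $r_j$-close to $W_j$.

Lemma \ref{trunc}, applied to $W^{(3)}$ and $r_j$, gives a constant $c$ and a
radius $s_2$. Apply Lemma \ref{growth} with this $c$, with
$\lambda_2=\omega(W_j)$, and with some $\lambda_1\in(\lambda,\lambda_2)$. It
gives a number $k$ and an admissible value $n=n_{j+1}>\max(n_j,c)$. Increase
$s_2$ so that $s_2\ge2n_{j+1}$. Now Lemma \ref{trunc}, applied to $W^{(2)}$ and
$s_2$, gives a radius $s_1$. Applied to $W^{(1)}$ and $s_1$, it gives a radius
$s_0$. Thus $s_0\ge s_1\ge s_2\ge r_j$.

\medskip
{\bf Step 2. A finite colored group.} As the prime $N$ tends to infinity,
$P_j/NZ_j$ converges to $P_j$. So for large $N$ Lemma \ref{trunc} gives a
marking of the finite group
$$Q_j=\Lambda_{\ell_j}\wr(P_j/NZ_j)$$
which makes it $s_0$-close to $W_j$. Put $D=B_{Q_j}(s_0)\setminus\{1\}$, and
$e=|P_j/NZ_j|$. Every non-trivial conjugacy class of $Q_j$ has at least $e$
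elements. Indeed, an element outside the base group has at least $168^{e/2}$
conjugates under the base group, and an element of the base group with support
of size $s\ge1$ has at least $2^se/s$ conjugates. Fix $N$ so large that
$e\ge10^4(|D|+7)$. If $j\ge1$, we also require that (D) remain true in $Q_j$ for
$n_j\le m\le n_{j+1}$. This involves only finitely many equalities and
inequalities.

Give $Q_j$ the pulled back coloring, and let $t_j^0(n)$ be the number of types
of words of $B(n)$. If $j\ge1$, we now change the coloring on some conjugacy
classes of subgroups $\la u_S\ra$, which we call {\em tags}. For
$m=n_j,\ldots,n_{j+1}$ in turn, we add tags until their total number is $f(m)$.
A tag added at time $m$ must contain a subgroup generated by a word of
$B(\kappa m)$, and must contain no subgroup of $\la g\ra$ with $g\in B(m)$. The
second requirement excludes at most $5^m$ classes, so the choice is possible by
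(D) and \eqref{pattern}. Give the tags distinct new positive colors.

From now on $Q_j$ has this coloring, and $t_j(n)$ is the number of types of
words of $B(n)$ in it. An element whose type has changed centralizes a tagged
subgroup. By \eqref{pattern} it lies in the base group. So its order is one of
the at most $24$ divisors of $|\Lambda_{\ell_j}|$, and its other color is $0$.
Words of $B(n)$ involve only tags added before time $n$. Together with (C), this
gives
\begin{equation}\label{count}
t_j(n)\le t_j^0(n)+24f(n),\qquad t_j^0(n)\le f(R_j)\qquad(j\ge1).
\end{equation}

\medskip
{\bf Step 3. A linear group.} Let $\Omega$ be the $Q_j$-set consisting of one
free orbit and, for each conjugacy class of subgroups $C$ of color $i>0$, of
$i|Q_j|/|N_{Q_j}(C):C|$ copies of $Q_j/C$. A generator of a subgroup of color
$i$ fixes exactly $i|Q_j|$ points. Non-trivial elements of orders other than
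$7$ and $11$ fix no points. So elements of the same type have the same cycle
structure on $\Omega$. Let $d=4|\Omega|$. The fixed subspace in $V$ of a subgroup
of order $\ell$ and color $i$ has dimension
\begin{equation}\label{dim}
4\bigl(|\Omega|+(\ell-1)i|Q_j|\bigr)/\ell .
\end{equation}

Let $I$ be the largest color in $Q_j$. Since $f$ is unbounded, we can choose
$R_{j+1}>\max(R_j,s_1,\kappa n_{j+1})$ so that
\begin{equation}\label{R}
f(R_{j+1})\ge2^{\nu(d)+10}(I+1)^2 .
\end{equation}
This choice is made before the choice of $p$.

By Step 1, the group $\Sigma_A(Q_j,D)$ is marked and $s_1$-close to $W^{(1)}$.
Let $\rho_t$ be its representation from Lemma \ref{deform}. Apply Lemma
\ref{special} to the matrices $\rho_t(g)$, $g\in B(R_{j+1})$, and to a large
prime $p\in\mathcal P_d$. We assume that all prime factors of $p\pi$ exceed
$60|Q_j|$; one more lower bound on $p$ appears in Step 4. Then $\rho_\tau$
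defines a marking of $\Gamma=\SL_d(\F_q)$. Give a subgroup of order
$\ell\in\{7,11\}$ in $\Gamma$ the color $i\in\{1,\ldots,I\}$ if its fixed
subspace has dimension \eqref{dim}, and the color $0$ if there is no such $i$.
The group $\Gamma$ has three properties.

\smallskip
(i) {\em For $g\in B(R_{j+1})$, the order of $g$ in $\Gamma$ is $bb'$ times its
order in $Q_j$, where $b\mid60$ and $b'\in\{1,p,\pi,p\pi\}$. The numbers
$\chi_7(g)$ and $\chi_{11}(g)$ are the same in $\Gamma$ and in $Q_j$.}

The first claim follows from Lemmas \ref{cycles} and \ref{special}. Let
$\ell\in\{7,11\}$ divide the order of $g$. An element of order $\ell$ in
$\la\rho_\tau(g)\ra$ has the same eigenvalues as an element of order $\ell$ in
$\la\rho_0(g)\ra$. The latter is conjugate to its image in $Q_j$ by Lemma
\ref{cycles}, because $\ell\nmid60$. Now use \eqref{dim}.

\smallskip
(ii) {\em $\Gamma$ is $s_1$-close to $W^{(1)}$.}

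If $g\in B(s_1)$ is non-trivial in $\Sigma_A(Q_j,D)$, then $\rho_0(g)\ne1$ by
Lemmas \ref{trunc}(c) and \ref{deform}(a). Hence $\rho_\tau(g)\ne1$ by Lemma
\ref{special}.

\smallskip
(iii) {\em Words of $B(R_j)$ that have the same type in $Q_j$ are conjugate in
$\Gamma$. Those that are non-trivial in $Q_j$ are non-central in $\Gamma$.}

By (ii) and the choice of $r_j$, a word $g\in B(R_j)$ has the same order in
$\Gamma$ and in $Q_j$. So $\rho_0(g)$ has this order too, and $g''=1$ in Lemma
\ref{special}. The stabilizers in $\Omega$ have orders $1$, $7$ or $11$. By Lemma
\ref{cycles}, $\rho_\tau(g)$ is therefore a semisimple matrix with the same
eigenvalues as the permutation matrix of $g\in Q_j$. These eigenvalues include
$1$ and depend only on the type of $g$. Finally, semisimple elements of
$\SL_d(\F_q)$ with the same eigenvalues are conjugate in $\SL_d(\F_q)$, since the
determinant is surjective on their centralizers in $\mathrm{GL}_d(\F_q)$.

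\medskip
{\bf Step 4. The next wreath product.} Use the expressions $X_1,X_2$ for the
marking of $W^{(2)}$ to evaluate words in $\Sigma_A(\Gamma,\emptyset)$. A word
$g\in B(R_{j+1})$ becomes a product of elements of the groups $A_x$,
$x\in S_g$, followed by its image $\bar g\in\Gamma$. The size of the set
$S_g\subset\Gamma$ is bounded independently of $p$. Let $D'$ be the smallest
symmetric set containing $B_\Gamma(s_1)\setminus\{1\}$ for which all the sets
$\la\bar g\ra S_g$ are cliques. Put $\Sigma=\Sigma_A(\Gamma,D')$. By (ii) and
Step 1, the groups $\Sigma$ and $A\wr\Gamma$ are marked and $s_2$-close to
$W^{(2)}$.

By (i), the elements $\bar g$ have orders $O(q^2)$. So $|D'|=O(q^4)$, while
$|\Gamma|\ge q^6$. Hence for large $p$ there are $k$ distinct points of $\Gamma$
no two of which form a clique. Killing $A_x$ for all the other points $x$ maps
the graph product of the $A_x$ onto the free product of $k$ copies of $A$. The
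kernel $K$ of $\Sigma\to A\wr\Gamma$ is mapped onto the kernel of the projection
from this free product to $A^k$, which is free of rank at least $k$. The group
$K$ has finite index in $\Sigma$, so it is finitely generated. Let $K_0/[K,K]$ be
the torsion subgroup of $K/[K,K]$, and put
$$P_{j+1}=\Sigma/K_0,\qquad Z_{j+1}=K/K_0,\qquad W_{j+1}=\Lambda'\wr P_{j+1}.$$
Then $Z_{j+1}$ is free Abelian of rank at least $k$. Give
$P_{j+1}/Z_{j+1}=A\wr\Gamma$ the coloring pulled back from $\Gamma$. The group
$P_{j+1}$ lies between $\Sigma$ and $A\wr\Gamma$, so it is $s_2$-close to
$W^{(2)}$. By Step 1, the group $W_{j+1}$ is marked and $r_j$-close to $W^{(3)}$,
and hence to $W_j$.

We check (A)--(D). For $n=n_{j+1}$ we have
$|B_{P_{j+1}}(n)|=|B_{W^{(2)}}(n)|\ge\omega(W_j)^n$. So Lemma \ref{growth}
applies, and gives (A).

A word $g\in B(R_{j+1})$ lies in the finite subgroup
$A^{\la\bar g\ra S_g}\rtimes\la\bar g\ra$ of $\Sigma$. By Lemma \ref{cycles},
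\begin{equation}\label{order}
\text{the order of $g$ in $W_{j+1}$ is $b''$ times its order in $\Gamma$, where }
b''\mid60|\Lambda'| .
\end{equation}
This gives (B).

The exponent of $\Lambda'\wr(P_{j+1}/NZ_{j+1})$ divides $60N|\Lambda'||\Gamma|$,
a number with at most $\nu(d)+10$ prime factors. So (C) follows from \eqref{R}.

For (D), let $m\ge n$ and $s=\lceil\kappa_0m/n\rceil$. Lemma \ref{growth}(a) gives
at least $\lambda^{\kappa_0m}\ge f(m)+2\cdot5^m$ sets $S$, and at most $5^m$ of
them have fewer than three elements. For each of the others, take the element
\eqref{path} with $b_0=a\iv$, with $b_i=a$ at the first visit to each point of
$S\setminus\{1\}$, and with $b_i=1$ otherwise. Multiply it on the right by
$(v_1\cdots v_s)\iv$. The result is conjugate to $u_S$ in the base group. Its
length is at most $2sn+(s+1)c\le4sn\le\kappa m$.

It remains to record the relations to be kept. A word $g\in B(R_j)$ has the same
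order in $\Gamma$, $\Sigma$, $P_{j+1}$ and $W_{j+1}$, since all these groups are
$r_j$-close to $W_j$. By Lemma \ref{cycles}, it is conjugate in $\Sigma$ to
$\bar g\in\Gamma$, and it is conjugate in $W_{j+1}$ to its image in $P_{j+1}$. A
non-central element of $\Gamma$ normally generates $\Gamma$. Since $A$ and
$\Lambda'$ are perfect and $D'\ne\emptyset$, the group $\Gamma$ normally generates
$\Sigma$, and $P_{j+1}$ normally generates $W_{j+1}$. So (iii) gives:
\begin{itemize}
\item[(E)] Words of $B(R_j)$ that have the same type in $Q_j$ are conjugate in
$W_{j+1}$. Each word of $B(R_j)$ is either trivial in $W_{j+1}$ or normally
generates it.
\end{itemize}
Property (E) is expressed by finitely many relations of $W_{j+1}$. We record them
for the next Step 1. This completes the construction.

\subsection{Proof of Theorem \ref{main}}

The group $W_{j+1}$ is $r_j$-close to $W_j$, and the $r_j$ increase to infinity.
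So the groups $W_j$ converge to a marked group $G$, which is $r_j$-close to $W_j$
and to $Q_j$ for every $j$. By the choice of $r_j$, the group $G$ has F\o lner
sets, so it is amenable. It is periodic by (B) and simple by (E). By (A) we have
$|B_G(j)|=|B_{W_j}(j)|\ge\lambda^j$, so $G$ has exponential growth.

Let us compare the types of a word $g\in B(R_{j+1})$ in $Q_j$ and in $Q_{j+1}$.
Its order in $Q_{j+1}$ is the same as in $W_{j+1}$. By (i) and \eqref{order}, this
is $bb'b''$ times its order in $Q_j$. Before the tags are added, the coloring of
$Q_{j+1}$ is pulled back along the marked homomorphism $Q_{j+1}\to\Gamma$. By (i)
and \eqref{pull}, each $\chi_\ell(g)$ is then the same as in $Q_j$ if
$\ell\nmid b''$, and is $0$ otherwise. This has three consequences.

First, the number of triples $(b,b',b'')$ is bounded by an absolute constant
$C_0$. So
\begin{equation}\label{step}
t^0_{j+1}(n)\le C_0t_j(n)\qquad(n\le R_{j+1}).
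\end{equation}

Second, $\ell_j$ does not divide $60|\Lambda_{\ell_{j+1}}|$, and the tags of
$Q_{j+1}$ consist of subgroups of order $\ell_{j+1}$. So $\chi_{\ell_j}(g)$ is the
same in $Q_j$ and in $Q_{j+1}$. Apply this to the words generating the tags of
$Q_j$, which lie in $B(R_{j+1})$. We get
\begin{equation}\label{lower}
t_{j+1}(\kappa m)\ge f(m)\qquad(j\ge1,\ n_j\le m\le n_{j+1}).
\end{equation}

Third, if $g\in B(R_j)$, then $b=b'=b''=1$. So the cyclic subgroup generated by
$g$ in $Q_{j+1}$ embeds in $\Gamma$, and contains no subgroup from the new tags.
Thus $g$ has the same type in $Q_j$ and in $Q_{j+1}$. By induction it has the same
type in all $Q_i$ with $i\ge j$.

If two words of $B(R_j)$ are conjugate in $G$, then they are conjugate in $Q_i$
for large $i$, so they have the same type in $Q_j$. The converse holds by (E).
Hence the conjugacy growth function of $G$ satisfies
$$g_c(n)=t_j(n)\qquad(n\le R_j).$$
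By \eqref{lower}, we have $g_c(\kappa m)\ge f(m)$ for all $m\ge n_1$. If $j\ge1$
and $R_j\le n\le R_{j+1}$, then \eqref{count} and \eqref{step} give
\begin{align*}
g_c(n)=t_{j+1}(n)&\le C_0t_j(n)+24f(n)\\
&\le C_0\bigl(f(R_j)+24f(n)\bigr)+24f(n)\le(25C_0+24)f(n).
\end{align*}
So $g_c$ is equivalent to $f$. \qed

\section{Groups with finitely many conjugacy classes}\label{last}

The only case left open by Theorem \ref{main} is the following.

\begin{prob}\label{open}
Is there an infinite finitely generated amenable group with finitely many
conjugacy classes?
\end{prob}

Our groups are limits of the finite marked groups $Q_j$. The next statement shows
that a solution of Problem \ref{open} by such a limit would also be an amenable
counterexample to the bounded Burnside problem. It follows that Theorem \ref{main}
describes all conjugacy growth functions of amenable limits of finite groups which
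do not have finite exponent.

\begin{prop}
If a limit $G$ of finite marked groups has finitely many conjugacy classes, then
$G$ has finite exponent.
\end{prop}

\proof Let $o_k(g)$ be the order of a word $g$ in the $k$-th finite group. Words
that are conjugate in $G$ have equal orders for large $k$. Let $g_1,\ldots,g_s$
represent the conjugacy classes of $G$. Pass to a subsequence on which the exponent
of each prime in each $o_k(g_i)$ is eventually constant or tends to infinity. If
$m\ne m'$ both divide $o_k(g)$ for all large $k$, then $g^m$ and $g^{m'}$ are not
conjugate in $G$. So there are only finitely many such divisors. Hence
$o_k(g)=b(g)\pi_k(g)$ for large $k$, where $b(g)$ is constant and all prime factors
of $\pi_k(g)$ tend to infinity.

Suppose that $G$ has an element of infinite order. Then $\prod_i\pi_k(g_i)>1$ for
large $k$. Let $p_k$ be the least prime factor of this product. We may assume that
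it divides $\pi_k(g)$ for a fixed $g$. There are integers $0<u<v$ and a word $h$
with $hg^uh\iv=g^v$ in $G$. For large $k$, the element $h$ acts on the subgroup of
order $p_k$ in $\la g\ra$ as multiplication by $v/u$. The order of this action
divides both $o_k(h)$ and $p_k-1$. By the minimality of $p_k$ it divides $b=b(h)$.
So $p_k$ divides $v^b-u^b$, which is impossible for large $k$. Thus $G$ is periodic,
and it has only finitely many orders of elements.
\endproof

\end{document}
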